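\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbf C}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\demo}{\noindent{\sc Proof.}\;}

\begin{document}
\title{On the syzygies of general curves and coincident root loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{12.5cm}{\small
{\sc Abstract.}
Let $C$ be a general curve of genus $s(r+1)$, mapped to $\P^r$ by a line bundle $L$ of degree $r(s+1)$. We show that $K_{i,1}(C,L)=0$ for $i\ge r/(s+1)$. This determines the length of the linear strand to within one, and for $s=1$ it is Voisin's theorem. For $s\ge2$ we show that $L$ has property $N_i$ whenever $i\le\frac{r+1}{s+2}-s$; the Minimal Syzygy Conjecture predicts the range $i\le\frac{r+2}{s+1}-2$. We also bound the linear strands of other Brill--Noether curves and of general sets of points. The proofs use linear sections of the locus of binary forms of order $r+s$ having an $r$-fold root.}

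\section{Introduction}

\subsection{}
Fix positive integers $r,s$, and let $C$ be a general complex curve of genus $g=s(r+1)$. It carries finitely many line bundles $L$ with
\[ \deg L=r(s+1),\qquad h^0(L)=r+1,\qquad h^1(L)=s. \]
These are the linear series with Brill--Noether number zero. We will call such a $(C,L)$ a {\sl general pair of type} $(r,s)$. If $s=1$, then $L$ is the canonical bundle.

Let $K_{i,q}(C,L)$ denote the Koszul cohomology groups. Recall that $L$ has property $N_i$ if $K_{j,q}(C,L)=0$ for all $j\le i$ and $q\ge2$. For $2\le n\le r$, the difference $\dim K_{n-1,1}-\dim K_{n-2,2}$ equals
\begin{equation}\label{bn}
b_n=\binom r{n-1}\frac{(n-1)(r+1-n)}{n\,(r+2-n)}\,\bigl(r+2-n(s+1)\bigr),
\end{equation}
see Lemma~\ref{euler}. One expects that one of the two groups always vanishes. In particular, the {\sl Minimal Syzygy Conjecture} (see \cite{F1,F2} and \cite[\S5]{AF}) asserts that
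\[ K_{i,2}(C,L)=0\quad\text{for}\quad 0\le i\le\frac{r+2}{s+1}-2. \]

For $s=1$ this is Green's conjecture for the general curve, proved by Voisin \cite{V1,V2}. For $i=0$ it is a case of the Maximal Rank Theorem \cite{F2,La}. Farkas \cite{F1} verified it by machine for $(r,s)=(7,2)$ and $(10,2)$. For $s\ge2$, we know of no earlier result which gives $N_i$ in a range growing linearly with $r$, or which locates the end of the linear strand. (For recent work on nonspecial embeddings of large degree, see \cite{LLP}.)

\subsection{}
Our first result concerns the linear strand.

\begin{Theorem}\label{thmA}\sl
For a general pair of type $(r,s)$, we have $K_{i,1}(C,L)=0$ whenever $i\ge r/(s+1)$.
\end{Theorem}

Let $\ell$ be the largest $i$ such that $K_{i,1}\ne0$, or zero if there is none. The theorem and formula (\ref{bn}) give
\[ \Bigl\lfloor\frac{r+1}{s+1}\Bigr\rfloor-1\le\ell\le\Bigl\lfloor\frac{r-1}{s+1}\Bigr\rfloor . \]
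The two sides differ by at most one. They agree if $r\equiv0$ or $-1$ modulo $s+1$, which is always so when $s=1$. The second result works from the other end of the resolution.

\begin{Theorem}\label{thmB}\sl
For $s\ge2$, a general pair of type $(r,s)$ has property $N_i$ whenever
\[ 0\le i\le\frac{r+1}{s+2}-s. \]
\end{Theorem}

The ratio of this bound to the conjectured one tends to $(s+1)/(s+2)$ when $s$ is fixed and $r\to\infty$. It tends to $1$ when $s\to\infty$ and $s^2/r\to0$. Together the two theorems determine $K_{n-1,1}$ and $K_{n-2,2}$ for all $2\le n\le r$ outside the interval
\[ \frac{r+1}{s+2}-s+2<n<\frac r{s+1}+1. \]
The conjecture itself remains open.

\subsection{}
Theorem~\ref{thmA} has consequences for other linear series, and for finite sets of points.

\begin{Corollary}\label{cor}\sl
Let $s\ge1$ and $i\ge r/(s+1)$. Then $K_{i,1}$ vanishes for
\begin{enumerate}
\item[(a)] a general curve of any genus $g\ge s(r+1)$, with a general $r$-dimensional linear series of any degree in which such series exist;
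\item[(b)] a general set of $\gamma\ge r(s+1)$ points in $\P^{r-1}$.
\end{enumerate}
\end{Corollary}

In (b), Lorenzini's Minimal Resolution Conjecture \cite{Lo} predicts vanishing exactly for $i\ge r(r+1)/\gamma-1$. That conjecture is true for $\gamma$ very large compared to $r$ \cite{HS}, but false for certain $\gamma$ a little larger than $r$ \cite{EPSW}. The corollary shows that for $\gamma\ge r^{3/2}+r$, the linear strand is at most two steps longer than predicted.

\subsection{}
The proofs come from the theory of binary forms. Put $d=r+s$, and let
\[ X=X_{(r,1^s)}\subseteq\P^d \]
be the coincident root locus of $d$-ics having a root of multiplicity at least $r$. These loci were studied by Weyman \cite{W1,W2}. The cases $r=2,3$ occur in the work of D'Andrea and Chipalkatti \cite{DC} on the discriminant, which was our starting point.

A general linear section of $X$ by a $\P^r$ is parametrised by a rational curve with $s(r+1)$ cusps. In \S\S\ref{sec.bundle}--\ref{sec.cusp} we show that this curve has the same linear syzygies as $X$, and that they are the sections of a vector bundle defined by the first transvectant. This gives Theorem~\ref{thmA}. For $s=1$, the locus $X$ is the tangent developable of the rational normal curve, and our strategy is that of Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW}. The vector bundle is due to Boralevi, Faenzi and Lella \cite{BFL}. Its exterior powers were used by Raicu, Sam, Weyman and Yang \cite{RSWY}, and \S\ref{sec.bundle} is close to their calculations. The use of cuspidal curves in Brill--Noether theory goes back to Eisenbud and Harris \cite{EH1}.

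For $s\ge2$ and $r\ge2s$ the cuspidal curves are not even projectively normal (compare the $K3$ sections in \cite{FP}). Hence Theorem~\ref{thmB} cannot follow from them by semicontinuity. In \S\ref{sec.smooth} we calculate, as a sum of residues, the obstruction to deforming a syzygy when the cusps are smoothed. We then show that it removes all the superfluous syzygies. Some examples are given in \S\ref{sec.ex}.

\section{Preliminaries}

\subsection{Koszul cohomology}\label{sec.koszul}
Our curves are connected and projective, with at worst nodes and ordinary cusps. Let $V\subseteq H^0(C,L)$ be a subspace of dimension $r+1$, and let $y:V\otimes\O_C\to L$ be the evaluation map. After trivialising $L$ locally, we see $y$ as a $V^*$-valued function.

For $\kappa\in\wedge^{n-1}V\otimes V$ and $v\in V^*$, write $\kappa(v)\in\wedge^{n-1}V$ for the result of applying $v$ to the last factor. Let $\iota_v$ denote contraction. We call $\kappa$ a {\sl cycle} if $\iota_y\kappa(y)=0$. Each $\omega\in\wedge^nV$ gives a trivial cycle $v\mapsto\iota_v\omega$, and
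\[ K_{n-1,1}=\{\text{cycles}\}/\wedge^nV. \]
The same definition applies to a finite set of points. The dimension of this group is upper semicontinuous in families.

Now assume that $V=H^0(L)$ generates $L$, and let $M=\ker y$. We will use the standard descriptions (see \cite[\S2]{AF})
\[ K_{n-1,1}=H^0(\wedge^{n-1}M\otimes L)/\wedge^nV,\]
\[ K_{i,q}=\ker\bigl(H^1(\wedge^{i+1}M\otimes L^{q-1})\to\wedge^{i+1}V\otimes H^1(L^{q-1})\bigr). \]
The {\sl Petri map} is the multiplication $V\otimes H^0(\omega_C\otimes L^{-1})\to H^0(\omega_C)$.

\begin{Lemma}\label{euler}\sl
Let $C$ be integral of genus $s(r+1)$, and let $\deg L=r(s+1)$. Assume that the Petri map is injective. Then $K_{i,q}=0$ for $q\ge3$ and $i\le r-2$. For $2\le n\le r$, the difference $\dim K_{n-1,1}-\dim K_{n-2,2}$ equals
\[ b_n=(n(s+1)-1)\binom rn-ns\binom{r+1}n+s\binom{r+1}{n-1}. \]
\end{Lemma}

\demo By hypothesis $H^0(M\otimes\omega_C\otimes L^{-1})=0$. Since $\wedge^jM\subseteq\wedge^{j-1}V\otimes M$, we get $H^0(\wedge^jM\otimes\omega_C\otimes L^{-k})=0$ for $j,k\ge1$. By Serre duality,
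\[ H^1(\wedge^jM\otimes L^q)=0\quad\text{for } j\le r-1,\ q\ge2. \]
This gives the first claim. The sequence
\[ 0\to\wedge^{n-1}M\otimes L\to\wedge^{n-1}V\otimes L\to\wedge^{n-2}M\otimes L^2\to0 \]
then shows that $h^1(\wedge^{n-1}M\otimes L)=\dim K_{n-2,2}+s\binom{r+1}{n-1}$. Now apply Riemann--Roch to $\wedge^{n-1}M\otimes L$. The resulting expression simplifies to (\ref{bn}). \qed

\subsection{Deformations}\label{sec.def}
Suppose that the Petri map is injective. Its dual $H^1(\O_C)\to V^*\otimes H^1(L)$ is then surjective, so the Euler sequence gives $H^1(C,T_{\P^r}|_C)=0$. Hence the map $C\to\P^r$ extends over a versal deformation of $C$. The base of this deformation is smooth, and its general fibre is a general smooth curve. It induces arbitrary deformations of the singular points.

By \cite{EH2}, the linear series with Brill--Noether number zero on a general curve are permuted transitively by monodromy. It is therefore enough to prove our theorems for the general member of one such family.

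\subsection{Binary forms}\label{sec.forms}
We write $S_m$ for the space of binary forms of order $m$, seen as polynomials of degree $\le m$ in one variable. Let $d=r+s$, and let $W=S_d$ in the variable $u$. For $z\in\P^1$, let $W^j_z\subseteq W$ be the subspace of forms vanishing to order $\ge j$ at $z$. These define subbundles
\[ W^j\simeq S_{d-j}\otimes\O(-j)\subseteq W\otimes\O_{\P^1}. \]
For finite $z$, let $\partial_z^k\in W^*$ be the functional $F\mapsto F^{(k)}(z)$. An element of $\wedge^nW$ lies in $\wedge^nW^j_z$ iff it is killed by contraction with $\partial_z^0,\dots,\partial_z^{j-1}$. Differentiation gives a $\C$-linear map of sheaves
\begin{equation}\label{nabla}
\nabla:\wedge^nW^{s+1}\lra\wedge^nW^s\otimes\omega_{\P^1}.
\end{equation}

Let $T_k$ be the space of symmetric polynomials in $u_1,\dots,u_n$ of degree $\le k$ in each variable. These are the forms of degree $k$ in the coefficients of
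\[ e(z)=(z-u_1)\cdots(z-u_n), \]
so $T_k=H^0(\P^n,\O(k))$ with $\P^n=\P S_n$. We identify $\wedge^nW$ with a space of alternating polynomials in the $u_i$. After division by the Vandermonde determinant,
\begin{equation}\label{hermite}
\wedge^nW^j_z=e(z)^j\,T_{d-j+1-n}.
\end{equation}
This is a form of Hermite reciprocity.

\section{The transvectant bundle}\label{sec.bundle}

Fix $n\ge2$, and put $U=S_{n(s+1)-2}$. For $0\neq e\in S_n$, consider the map
\[ S_{ns}\lra U,\qquad G\longmapsto s\,e'G-e\,G'. \]
Up to a scalar it is the transvectant $(e,G)_1$. Its kernel is spanned by $e^s$, since a rational function with zero derivative is constant. Thus we have exact sequences of vector bundles on $\P^n$,
\begin{equation}\label{seqs}
\begin{gathered}
0\to\O(-s)\to S_{ns}\otimes\O\to\F\to0,\\
0\to\F(-1)\to U\otimes\O\to\E\to0.
\end{gathered}
\end{equation}
The bundle $\E$ has rank $n-1$ and determinant $\O((n-1)s)$.

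\begin{Proposition}\label{bundle}\sl
If $r\le(n-1)(s+1)$, then $H^0(\E^*(r-n))=0$. If $r\ge n(s+1)-2$, then
\[ h^0(\E^*(r-n))=(n(s+1)-1)\binom rn-(ns+1)\binom{r+1}n+\binom{r+s+1}n. \]
\end{Proposition}

\demo We have $\E^*(r-n)=\wedge^{n-2}\E(k)$ with $k=r-n-(n-1)s$. By (\ref{seqs}), this bundle has a left resolution whose $b$-th term is
\[ \wedge^{n-2-b}U\otimes\Sym^b\F(k-b),\qquad 0\le b\le n-2. \]
In turn, $\Sym^b\F(k-b)$ is the cokernel of an injection
\[ \Sym^{b-1}S_{ns}\otimes\O(k-b-s)\lra\Sym^bS_{ns}\otimes\O(k-b). \]
Hence $H^q(\wedge^{n-2}\E(k))$ vanishes provided that
\[ H^{q+b}(\O(k-b))=H^{q+b+1}(\O(k-b-s))=0\quad\text{for }0\le b\le n-2. \]
This holds if $q=0$ and $k<0$, which is the first claim. It also holds if $q\ge1$ and $k\ge s-2$, because then all the twists are at least $-n$. In that case $h^0$ equals the Euler characteristic, which we read off from (\ref{seqs}). \qed

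\section{The linear syzygies of $X$}\label{sec.X}

\subsection{}
By apolarity, the forms having an $r$-fold root at $z$ correspond to $(W^{s+1}_z)^\perp\subseteq W^*$. Thus $X$ is the union of the projectivisations of these spaces. To $\kappa\in\wedge^{n-1}W\otimes W$ we attach the symmetric bilinear map
\[ Q(v,w)=\iota_v\kappa(w)+\iota_w\kappa(v)\in\wedge^{n-2}W\qquad(v,w\in W^*). \]
Let $Z=Z(r,s)$ be the space of those $\kappa$ for which $Q$ vanishes on every $(W^{s+1}_z)^\perp$, taken modulo $\wedge^nW$. In other words, $Z=K_{n-1,1}(X)$.

We may see $Q$ as a symmetric polynomial $Q(u,u')$ with coefficients in $\wedge^{n-2}W$. Let $a$ be its order of vanishing along $u=u'$, which is even. Then $Q(\partial_z^j,\partial_z^k)=0$ for $j+k<a$, whereas for $j+k=a$ it is nonzero at a general $z$. Hence $\kappa$ represents an element of $Z$ iff
\[ Q=(u-u')^{2s+2}\,\widetilde Q(u,u') \]
for a polynomial $\widetilde Q$. In this case put $\theta_\kappa(z)=\widetilde Q(z,z)$. We have
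\begin{equation}\label{jets}
Q(\partial_z^j,\partial_z^k)=
\begin{cases}0&\text{if }j+k<2s+2,\\
(-1)^k(2s+2)!\;\theta_\kappa(z)&\text{if }j+k=2s+2.\end{cases}
\end{equation}
Apply the identity $\iota_{v_1}Q(v_2,v_3)+\iota_{v_2}Q(v_3,v_1)+\iota_{v_3}Q(v_1,v_2)=0$ to $\partial_z^j,\partial_z^{s+1},\partial_z^{s+1}$ with $j\le s+1$. It shows that
\begin{equation}\label{theta}
\theta_\kappa(z)\in\wedge^{n-2}W_z^{s+2}.
\end{equation}

\subsection{}
Let $\kappa$ represent an element of $Z$. By the exactness of the Koszul complex, locally on $\P^1$ there is a $\wedge^nW$-valued function $\sigma$ such that
\begin{equation}\label{sigma}
\iota_v\sigma=\kappa(v)\quad\text{for all }v\in(W^{s+1})^\perp.
\end{equation}
It is unique modulo $\wedge^nW^{s+1}$. Thus it defines a global section of the quotient $(\wedge^nW\otimes\O)/\wedge^nW^{s+1}$, and hence a class in $H^1(\wedge^nW^{s+1})$.

\begin{Proposition}\label{Z}\sl
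The derivative $\sigma'$ lies in $\wedge^nW^s$. The construction above gives isomorphisms
\[ Z\simeq\ker H^1(\nabla)\simeq H^0(\P^n,\E^*(r-n)). \]
\end{Proposition}

\demo We use the identity
\[ \iota_{\partial_z^j}\,\sigma'=(\iota_{\partial_z^j}\,\sigma)'-\iota_{\partial_z^{j+1}}\,\sigma. \]
Together with (\ref{sigma}), it shows that $\iota_{\partial_z^j}\sigma'=0$ for $j<s$. This is the first claim.

Conversely, take a global section $\sigma$ of the quotient such that $\sigma'\in\wedge^nW^s$. Contraction with the evaluation map $W\otimes\O\to\O(d)$ gives an element $\kappa\in\wedge^{n-1}W\otimes H^0(\O(d))$ with $\kappa(\partial_z^0)=\iota_{\partial_z^0}\sigma$. By the same identity and induction, $\kappa(\partial_z^j)=\iota_{\partial_z^j}\sigma$ for $j\le s$. Thus (\ref{sigma}) holds, and $Q$ vanishes on $(W^{s+1})^\perp$.

The two constructions are mutually inverse, and the trivial $\kappa$ correspond to the constant $\sigma$. Since $H^1(\O)=0$, every class in $H^1(\wedge^nW^{s+1})$ comes from a section $\sigma$ of the quotient, which is unique up to a constant. Since $H^0(\omega_{\P^1})=0$, the class is killed by $H^1(\nabla)$ iff $\sigma'\in\wedge^nW^s$. This gives the first isomorphism.

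By (\ref{hermite}), the map $\nabla$ sends $\varphi(z)\,e^{s+1}\tau$ to $(\varphi'e+(s+1)\varphi e')\,e^s\tau\,dz$ for $\tau\in T_{r-n}$. By Serre duality, $H^1(\nabla)$ is a map
\[ U^*\otimes T_{r-n}\lra S_{ns}^*\otimes T_{r-n+1}. \]
For $G\in S_{ns}$, integration by parts gives
\[ \operatorname{Res}\,(\varphi'e+(s+1)\varphi e')\,G\,dz=\operatorname{Res}\,\varphi\,(s\,e'G-e\,G')\,dz. \]
Hence this map is the transpose of the transvectant of \S\ref{sec.bundle}, and its kernel is $H^0(\E^*(r-n))$. \qed

\subsection{}
The next result is obtained by comparing $X_{(r,1^s)}$ with the larger locus $X_{(r-1,1^{s+1})}$ in the same $\P^d$.

\begin{Proposition}\label{indep}\sl
Assume $r+1\ge n(s+2)$. For distinct points $z_1,\dots,z_h\in\C$ with $h\le r$, the map
\[ Z\lra\bigoplus_{a=1}^h\wedge^{n-2}W_{z_a}^{s+2},\qquad\kappa\longmapsto(\theta_\kappa(z_a))_a \]
is surjective.
\end{Proposition}

\demo The polynomial $\theta_\kappa$ has degree $\le2(d-2s-2)$ in $z$. See its coefficients as alternating polynomials in $u_1,\dots,u_{n-2}$. By (\ref{theta}),
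\[ \theta_\kappa=\tilde\theta_\kappa\cdot\prod_i(z-u_i)^{s+2},\qquad\tilde\theta_\kappa\in S_\alpha\otimes\wedge^{n-2}S_{r-2}, \]
where $\alpha=2r-n(s+2)$. The kernel of $\kappa\mapsto\tilde\theta_\kappa$ consists of those $\kappa$ for which $(u-u')^{2s+4}$ divides $Q$, so it is $Z(r-1,s+1)$. The dimension formula of Proposition~\ref{bundle} applies to both $(r,s)$ and $(r-1,s+1)$. The difference of the two dimensions is
\[ 2(n-1)\binom{r-1}{n-1}-(ns+1)\binom{r-1}{n-2}=(\alpha+1)\binom{r-1}{n-2}. \]
Hence $\kappa\mapsto\tilde\theta_\kappa$ is onto. Since $\alpha+1\ge r\ge h$, the claim follows by interpolation. \qed

\section{The cuspidal sections}\label{sec.cusp}

\subsection{}\label{sec.constr}
Let $\Lambda\subseteq W$ be a general subspace of dimension $s$, and put $V=W/\Lambda$. The Wronskian $\Wr=\Wr(\Lambda)$ is a form of order $g=s(r+1)$. The Wronski map $\operatorname{Gr}(s,W)\to\P S_g$ is a morphism defined by Pl\"ucker sections between varieties of dimension $g$, so it is finite and surjective. We may therefore assume that it is \'etale at $\Lambda$, and that $\Wr$ has $g$ simple roots $z_a\in\C$. At each $z_a$, the orders of vanishing of $\Lambda$ are $0,1,\dots,s-2,s$.

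Let $C$ be the curve obtained from $\P^1$ by making an ordinary cusp at each $z_a$. Its local functions are those whose derivative vanishes at $z_a$. The local sections of $\omega_C$ are the differentials with at most a double pole, and no residue, at $z_a$.

Away from the $z_a$ we have $W=\Lambda\oplus W_z^s$. Let $P(z):W\to\Lambda$ and $\pi(z)=1-P(z)$ be the two projections. Thus $P(z)F$ is the element of $\Lambda$ which has the same $(s-1)$-jet at $z$ as $F$. Differentiating this condition gives the formula for variation of constants,
\begin{equation}\label{dP}
P'(z)=\lambda_z\otimes\D_z.
\end{equation}
Here $\lambda_z\in\Lambda\cap W_z^{s-1}$ is normalised by $\partial_z^{s-1}\lambda_z=1$, and $\D$ is the monic differential operator of order $s$ with kernel $\Lambda$. Both $\Wr\cdot\lambda$ and
\begin{equation}\label{op}
\Wr\cdot\D=\Wr\cdot\partial_z^s-\Wr'\cdot\partial_z^{s-1}+\cdots
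\end{equation}
have polynomial coefficients, and neither vanishes at $z_a$.

An exact differential has no residues. Hence $dP$ is a map $V\otimes\O_C\to\Lambda\otimes\omega_C$ of rank one at every point of $C$. (For $z=\infty$, change the coordinate.) Let $L$ be its image, and let $y:V\otimes\O_C\to L$ be the resulting surjection. Locally $y$ is a unit multiple of (\ref{op}). Since $\Lambda\cap W_z^{s+1}=0$ for all $z$, the pullback of $\ker y$ to $\P^1$ is $W^{s+1}$. Therefore $\deg L=r(s+1)$, and $y$ maps $C$ into $X\cap\P(\Lambda^\perp)$.

\begin{Lemma}\label{petri}\sl
We have $H^0(C,L)=V$, and the Petri map is bijective.
\end{Lemma}

\demo The map $V\to H^0(L)$ is injective, because $\ker\D=\Lambda$. Suppose that $h^0(L)\ge r+2$. We would get a series of dimension $r+1$ and degree $r(s+1)$ on $\P^1$ with ramification weight at least $r+1$ at each $z_a$. The Pl\"ucker formula would give $s(r+1)^2\le(r+2)(rs-1)$, which is false. Hence $h^0(L)=r+1$ and $h^1(L)=s$.

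The inclusion $L\subseteq\Lambda\otimes\omega_C$ gives a map $\Lambda^*\to H^0(\omega_C\otimes L^{-1})$. The induced multiplication $\operatorname{Hom}(\Lambda,V)\to H^0(\omega_C)$ sends $B$ to $d\operatorname{tr}(P\widetilde B)$, where $\widetilde B:\Lambda\to W$ is a lift of $B$. Now $\operatorname{tr}(P\widetilde B)$ is the logarithmic derivative of $\Wr$ in the direction $\widetilde B$. Since the Wronski map is \'etale at $\Lambda$, this function is constant only for $B=0$. The lemma follows by counting dimensions. \qed

\begin{Proposition}\label{section}\sl
Reduction modulo $\Lambda$ gives an isomorphism $Z\simeq K_{n-1,1}(C,L)$.
\end{Proposition}

\demo Since $y\in(W^{s+1})^\perp$, an element of $Z$ reduces to a cycle. Conversely, let $\bar\kappa$ be a cycle. Locally on $\P^1$ we can solve $\iota_y\bar\sigma=\bar\kappa(y)$ with $\bar\sigma\in\wedge^nV\otimes\O$, uniquely modulo $\wedge^nW^{s+1}$. This defines an injection
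\[ K_{n-1,1}(C,L)\lra H^1(\P^1,\wedge^nW^{s+1}). \]
Its composite with the reduction map is the isomorphism $Z\simeq\ker H^1(\nabla)$ of Proposition~\ref{Z}. It remains to show that its image is killed by $H^1(\nabla)$.

The map $W^s\to V\otimes\O$ has determinant $\Wr$. Its image consists of the sections whose value at each $z_a$ is killed by $y(z_a)$. Hence $\wedge^nW^s$ is identified with the sheaf of sections of $\wedge^nV\otimes\O$ whose value at each $z_a$ is killed by $\iota_{y(z_a)}$.

Trivialise $L$ on $C$ near $z_a$, so that $y'(z_a)=0$. Differentiating $\iota_y\bar\sigma=\bar\kappa(y)$ gives $\iota_y\bar\sigma'=0$ at $z_a$. Thus each $d\bar\sigma$ is a local section of $\wedge^nW^s\otimes\omega_{\P^1}$. Therefore $\nabla$ sends the cocycle formed by the differences of the $\bar\sigma$ to a coboundary. \qed

\subsection{Proof of Theorem~\ref{thmA}}
Let $n=i+1$, so that $r\le(n-1)(s+1)$. By Propositions~\ref{bundle}, \ref{Z} and \ref{section}, the cuspidal curve has $K_{i,1}=0$. By Lemma~\ref{petri} and \S\ref{sec.def} it deforms to a general pair, and we conclude by semicontinuity. \qed

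\subsection{Proof of Corollary~\ref{cor}}
For (a), we may increase $s$ and assume $s=\lfloor g/(r+1)\rfloor$. Attach $g-s(r+1)$ general secant lines to the cuspidal curve. The new curve has genus $g$ and degree $g+r-s$. The bundle $\omega\otimes L^{-1}$ has degree $-1$ on each line, so its sections are unchanged. Hence the series is still complete, and the Petri map is still injective. A cycle on the new curve is a cycle on the old one, so $K_{i,1}=0$. By \S\ref{sec.def}, this proves (a) in degree $g+r-s$, which is the least possible.

Adding base points does not change the cycles. In higher degrees, the variety of linear series on a general curve is irreducible (see \cite[Ch.~V]{ACGH}). Hence (a) follows by semicontinuity.

For (b), take a general pair, and a general $x\in V$ with divisor $\Gamma$. Let $R=\bigoplus_qH^0(L^q)$. As $x$ is a nonzerodivisor, the Koszul cohomology of $R$ over $V$ equals that of $R/xR$ over $V/\C x$. Now $R/xR$ equals $V/\C x$ in degree one, and embeds in $H^0(\O_\Gamma)$ in degree two. Hence $K_{i,1}$ vanishes for the $r(s+1)$ points of $\Gamma$ in $\P^{r-1}$. The same then holds for general points, and for any larger set. \qed

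\section{Smoothing the cusps}\label{sec.smooth}

Henceforth assume $s\ge2$ and $r\ge4$. If $r\ge n(s+1)-2$, then Lemma~\ref{euler} and Proposition~\ref{bundle} give
\begin{equation}\label{excess}
\begin{aligned}
\dim Z-b_n&=\binom{r+s+1}n-\binom{r+1}n-s\binom{r+1}{n-1}\\
&=\dim\bigl((\wedge^2\Lambda)\wedge(\wedge^{n-2}W)\bigr).
\end{aligned}
\end{equation}
The last space is to be understood as a subspace of $\wedge^nW$. We will construct an obstruction map from $Z$ onto it.

\subsection{}
Let $t=z-z_a$ be the local coordinate at a cusp, and put $p=t^2$, $q=t^3$. Consider a first-order deformation of the map $C\to\P^r$ in which the cusp at $z_a$ deforms to
\begin{equation}\label{local}
q^2=p^3+2\,c_a\,\eps\,p\qquad(c_a\in\C,\ \eps^2=0).
\end{equation}
The space $\Lambda\cap W_{z_a}^{s-2}$ has dimension two. Let $\beta_a\in\wedge^2\Lambda$ span its exterior square.

\begin{Proposition}\label{obstruction}\sl
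There are nonzero constants $\Bbbk_a$ with the following property. If the image of $\kappa\in Z$ extends to a cycle on the deformed curve, then
\[ \sum_a\Bbbk_a\,c_a\;\beta_a\wedge\theta_\kappa(z_a)=0\quad\text{in }\wedge^nW. \]
\end{Proposition}

\demo We will construct a $\wedge^nW$-valued rational differential on $\P^1$ whose residues are the terms of this sum.

\smallskip
{\sl Step 1: the differential.} With $\sigma$ as in (\ref{sigma}), put
\[ \eta(w)=\kappa(w)-\iota_w\sigma\qquad(w\in W^*). \]
For $v\in(W^{s+1})^\perp$ we have $\iota_v\eta(w)=Q(v,w)$. Formula (\ref{jets}) now gives
\begin{equation}\label{eta}
\begin{aligned}
\eta(\partial_z^k)&\in\wedge^{n-1}W_z^{s+1}&&\text{for }k\le s+1,\\
\eta(\partial_z^k)&\in\wedge^{n-1}W_z^{s-1}&&\text{for }k\le s+3.
\end{aligned}
\end{equation}
Using (\ref{theta}) as well, it gives
\begin{equation}\label{eta2}
\eta(\partial_z^{s+4})\equiv\Bbbk\,(u-z)^{s-2}\wedge\theta_\kappa(z)\mod\wedge^{n-1}W_z^{s-1},
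\end{equation}
with a constant $\Bbbk\ne0$.

Away from the cusps, trivialise the deformed curve and line bundle locally, and write the deformed map as $y+\eps\dot y$. Another trivialisation changes $\dot y$ by a combination of $y$ and $y'$. Let the extended cycle be the reduction of $\kappa+\eps\dot\kappa$, where $\dot\kappa\in\wedge^{n-1}W\otimes W$, and put
\[ \tau=\eta(\dot y)+\dot\kappa(y). \]
This is a local section of $\wedge^{n-1}W\otimes L$. The cycle condition says that
\begin{equation}\label{cycle}
\iota_y\tau=Q(y,\dot y)+\iota_y\dot\kappa(y)\quad\text{maps to zero in }\wedge^{n-2}V.
\end{equation}

Both $y$ and $y'$ lie in $(W^{s+2})^\perp$. Hence, by (\ref{eta}), a change of $\sigma$ or of the trivialisation alters $\tau$ by a section of $\wedge^{n-1}W^{s+1}\otimes L$. Let $\pi$ act on $\wedge^{n-1}W$ through its exterior power. Then $(\pi-1)\tau$ is independent of all choices. Apply the inclusion $L\subseteq\Lambda\otimes\omega_C$ to it, followed by exterior multiplication. We get a $\wedge^nW$-valued differential $\Omega$, which is regular away from the $z_a$.

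\smallskip
{\sl Step 2: local expansions.} Fix a cusp, and use the coordinate $t$, so that the cusp is at $0$. Trivialise $L$ on $C$ near it. Then $dP=\mu\otimes y\,dt/t^2$, where
\[ y=y_0+t^2y_2+t^3y_3+\cdots,\qquad\mu=\mu_0+O(t^2), \]
and $\mu_0$ spans $\Lambda\cap W_0^s$. Thus $\Omega=\mu\wedge(\pi-1)\tau\;dt/t^2$.

Choose a complement $\Lambda_0$ to $\mu_0$ in $\Lambda$. Then $W=\Lambda_0\oplus W_t^{s-1}$ for all small $t$, including $t=0$. Let $P_0$ and $\pi_0$ be the two projections. For $t\ne0$, the difference $\pi-\pi_0$ takes its values in $\Lambda\cap W_t^{s-1}=\C\mu$. Hence
\[ \Omega=\mu\wedge(\pi_0-1)\tau\;dt/t^2. \]
Let $\nu$ span $\Lambda_0\cap W_0^{s-2}$, so that $\mu_0\wedge\nu$ is a nonzero multiple of $\beta_a$.

On the punctured neighbourhood, the deformation (\ref{local}) is trivialised by $p=t^2$, $q=t^3+c_a\eps/t$. The deformed map is a power series in $p,q,\eps$. At $\eps=0$, its coefficients of $q$ and $pq$ are $y_3$ and $y_5$. Therefore
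\[ \dot y=w+\frac{c_a}t\,v,\qquad v=y_3+t^2y_5+O(t^3), \]
where $w$ is a $V^*$-valued power series with no linear term. Accordingly,
\[ \tau=\tau_0+\frac{c_a}t\,\eta(v),\qquad\tau_0=\eta(w)+\dot\kappa(y). \]

\smallskip
{\sl Step 3: the term $\tau_0$ has no residue.} Its contribution is
\[ \mu_0\wedge\bigl[(\pi_0-1)\tau_0'+\pi_0'\,\tau_0\bigr]_{t=0}. \]
Since $w$ and $y$ have no linear terms, $\tau_0'(0)=-\iota_{w(0)}\sigma'(0)$. This lies in $\wedge^{n-1}W_0^s$ by Proposition~\ref{Z}, so it is killed by $\pi_0-1$.

Next apply (\ref{dP}) to $\Lambda_0$. Up to a scalar, $y_0$ is the only functional of order $\le s-1$ at $0$ which kills $\Lambda_0$. Hence $P_0'(0)$ is a multiple of $\nu\otimes y_0$, and the second summand contributes a multiple of
\[ \mu_0\wedge\nu\wedge\pi_0\bigl(\iota_{y_0}\tau_0(0)\bigr). \]
The coefficient of $t^3$ in the identity $Q(y,y)=0$ gives $Q(y_0,y_3)=0$. Hence $\iota_y\eta(v)=Q(y,v)=O(t^2)$. By (\ref{cycle}), the element $\iota_{y_0}\tau_0(0)$ maps to zero in $\wedge^{n-2}V$. Since $\pi_0(0)$ maps $\Lambda$ to $\C\mu_0$, the displayed product vanishes.

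\smallskip
{\sl Step 4: the polar term.} By (\ref{op}), after scaling by a constant,
\[ y=(t+O(t^2))\,\partial_t^s+(-1+O(t))\,\partial_t^{s-1}+\text{terms of lower order}. \]
Substitute $\partial_t^k=\sum_j\frac{t^j}{j!}\,\partial_0^{k+j}$. This shows that $y_j=\frac{j-1}{j!}\,\partial_0^{s+j-1}$ plus terms of lower order. In particular,
\[ y_3=\tfrac13\,\partial_0^{s+2}+\cdots,\qquad y_5=\tfrac1{30}\,\partial_0^{s+4}+\cdots. \]
Now substitute back $\partial_0^k=\sum_j\frac{(-t)^j}{j!}\,\partial_t^{k+j}$. Modulo the span of $\partial_t^0,\dots,\partial_t^{s+3}$, we get
\[ v\equiv\bigl(\tfrac16+\tfrac1{30}\bigr)\,t^2\,\partial_t^{s+4}+O(t^3). \]
The map $\pi_0-1$ kills $\wedge^{n-1}W_t^{s-1}$. Hence, by (\ref{eta}) and (\ref{eta2}),
\[ (\pi_0-1)\,\eta(v)=-\tfrac15\,\Bbbk\;t^2\,\bigl(P_0(0)(u-z_a)^{s-2}\bigr)\wedge\theta_\kappa(z_a)+O(t^3). \]
The vector $P_0(0)(u-z_a)^{s-2}$ is a nonzero multiple of $\nu$. Thus the residue of $\Omega$ at $z_a$ is $\Bbbk_a\,c_a\,\beta_a\wedge\theta_\kappa(z_a)$, where $\Bbbk_a\ne0$ does not depend on $\kappa$. The residue theorem completes the proof. \qed

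\subsection{}
It remains to choose the cusps which are to be smoothed.

\begin{Lemma}\label{cover}\sl
Let $m\ge0$ and $k=m+s-1$, and assume $(s+2)k\le d+1$. For general $\Lambda$, there is a set $A$ of $sk$ cusps such that
\[ \sum_{a\in A}\beta_a\otimes\wedge^mW_{z_a}^{s+2}=\wedge^2\Lambda\otimes\wedge^mW. \]
\end{Lemma}

\demo It is enough to find one subspace $\Lambda$, not necessarily general, and $sk$ distinct roots of its Wronskian at which $\dim(\Lambda\cap W_z^{s-2})=2$ and the equality holds. Indeed, the Wronskian of any nearby subspace has roots near the given ones, and both conditions are open.

Choose general sets $G_1,\dots,G_s\subseteq\C$, each of $k$ points, and put
\[ f_j=\prod_{z\in G_j}(u-z)^s\in W. \]
These forms are linearly independent, since they specialise to powers of $s$ distinct linear forms. Let $\Lambda$ be their span. Its Wronskian vanishes on each $G_j$.

Fix $j$, and let $\Lambda_j$ be the span of the $f_l$ with $l\ne j$. For general $z$, the space $\Lambda_j\cap W_z^{s-2}$ is a line $\C\gamma_z$. The $\gamma_z$ span $\Lambda_j$, because in characteristic zero the osculating hyperplanes of a nondegenerate curve have no common point. Since $\Lambda_j$ does not depend on $G_j$, any $s-1$ of the vectors $\gamma_z$ with $z\in G_j$ form a basis of $\Lambda_j$. For $z\in G_j$, the space $\Lambda\cap W_z^{s-2}$ has basis $f_j,\gamma_z$.

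As $(s+2)k\le d+1$, the functionals $\partial_z^l$ with $z\in G_j$ and $l\le s+1$ are independent. Extend them to a basis of $W^*$, and consider the dual basis of $W$. A product of $m$ distinct basis vectors lies in $\wedge^mW_z^{s+2}$ for all but at most $m$ of the points $z\in G_j$. Thus it does so for at least $s-1$ of them. Hence the terms with $z\in G_j$ already span $(f_j\wedge\Lambda)\otimes\wedge^mW$. Now sum over $j$. \qed

\subsection{Proof of Theorem~\ref{thmB}}
Let $0\le m\le i$ and $n=m+2$. By hypothesis $r+1\ge(s+2)(m+s)$. Hence Lemma~\ref{cover} applies, and Proposition~\ref{indep} applies to the resulting set $A$ of $sk\le r$ cusps. Together they show that
\[ \Theta:Z\lra(\wedge^2\Lambda)\wedge(\wedge^{n-2}W),\qquad\kappa\longmapsto\sum_{a\in A}\Bbbk_a\,\beta_a\wedge\theta_\kappa(z_a) \]
is surjective. By (\ref{excess}), its kernel has dimension $b_n$.

By \S\ref{sec.def}, the base of the versal family contains a formal arc which induces (\ref{local}), with $c_a=1$ for $a\in A$ and $c_a=0$ otherwise. The cycles over $\C[[\eps]]$ form a saturated submodule of $(\wedge^{n-1}V\otimes V)[[\eps]]$, since the family is flat. Their reduction modulo $\eps$ is therefore a vector space whose dimension equals the generic rank. By Propositions~\ref{section} and \ref{obstruction}, the image of this space in $K_{n-1,1}(C,L)$ lies in $\ker\Theta$.

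Thus $\dim K_{n-1,1}\le b_n$ at the generic point of the arc. By semicontinuity the same holds for a general pair. Lemma~\ref{euler} now gives $K_{m,q}=0$ for all $q\ge2$. \qed

\section{Examples}\label{sec.ex}

\subsection{Genus ten}
Let $(r,s)=(4,2)$ and $n=2$. Then $X$ is the nullcone of binary sextics, and $Z$ is spanned by the quadratic invariant $Q=(u-u')^6$. The cuspidal curve of degree $12$ in $\P^4$ lies on this quadric, although $b_2=0$. Here $\theta_\kappa$ is a nonzero constant. By Proposition~\ref{obstruction}, the quadric disappears when a single cusp is deformed as in (\ref{local}). This recovers the fact that the locus studied in \cite{FP} is a proper subvariety of $\mathcal M_{10}$.

\subsection{Speciality two}
Let $s=2$, so that $L$ is residual to a pencil of minimal degree on a curve of genus $2r+2$. Theorem~\ref{thmB} gives $N_i$ for $r\ge4i+7$, while the conjecture asks for $r\ge3i+4$. Theorem~\ref{thmA} determines the length of the linear strand unless $r\equiv1$ modulo $3$. The excluded values are exactly those for which $b_n=0$ for some $n$, that is, those which give the virtual divisors of \cite{F1}.

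For instance, a general curve of genus $26$ and degree $36$ in $\P^{12}$ has the following values of $\dim K_{i,q}$.
\[ \begin{array}{c|cccc}
 &i=1&i=2&i=3&i=4\\ \hline
q=1&44&200&297+x&0\\
q=2&0&x&352&-b_6
\end{array} \]
The integer $x$ is the only entry of the Betti table left undetermined. By (\ref{excess}) it is at most $78$, and the conjecture says that it is zero.

\end{document}
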